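\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IE}{{\mathbb E}}
\newcommand{\Po}{{\mathtt P}_{\omega}}
\newcommand{\Qo}{{\mathtt Q}_{\omega}^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Ec}{{\mathcal E}}
\newcommand{\Zc}{{\mathcal Z}}
\newcommand{\sE}{{\mathsf E}}
\newcommand{\sM}{{\mathsf M}}
\newcommand{\sN}{{\mathsf N}}
\newcommand{\pen}{{\mathfrak p}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Op}{O_{\prec}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\title{Random walks among random conductances in a slab:\\
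from the conditional quenched CLT to the white noise polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We condition the random walk among i.i.d.\ uniformly elliptic conductances on $\Z^d$, $d\ge2$, to stay in a slab of width $W$ up to time $n$, and we find the quenched limit law of its motion along the slab. For polynomial widths, the limit is Brownian when $W\gg n^{(5-d)/10}$. When $d\in\{2,3,4\}$ and $W$ is of order $n^{(5-d)/10}$, the conditional CLT fails. The limit is then the polymer measure in a $(d-1)$-dimensional white noise potential, and the normalized confinement probability converges to the solution of the parabolic Anderson model. The law of the conductances is fixed and its contrast is arbitrary.
\\[.3cm]\textbf{Keywords:} random conductance model, conditioned random walk, Anderson Hamiltonian, stochastic homogenization
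\\[.3cm]\textbf{AMS subject classifications:} 60K37, 60F17, 60H25, 35B27
\end{abstract}

\section{Introduction and results}

This paper concerns the random walk among random conductances, conditioned on an event of very small probability. Every edge of $\Z^d$ carries a random weight, and the walk leaves a site through an edge with probability proportional to its weight. Without conditioning, the rescaled walk is close to a Brownian motion in almost every environment, see the survey~\cite{Bis}. For i.i.d.\ weights there is also a quantitative theory~\cite{GO,AD,DGO}.

Gallesco, Gantert, Popov and Vachkovskaia~\cite{GGPV} called for limit laws beyond this setting and proved one. Conditioned to stay in a half-space, the walk converges to a linear image of a Brownian meander and an independent $(d-1)$-dimensional Brownian motion. The walk reflected in a half-space was treated later in~\cite{CCK}. In these results, the covariance is the only trace that the environment leaves in the limit. Here we ask how much conditioning this homogenized picture can bear. We add a second wall at distance $W$ from the first, find the value of $W$ at which the Brownian limit breaks down, and identify the law that replaces it.

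Let us describe the model precisely. Put $m=d-1\ge1$ and write $x=(x_1,x')\in\Z\times\Z^m$. The conductances $\omega_e$, indexed by the nearest-neighbor edges, have law $\IP$ and satisfy the following.

\medskip\noindent
\textbf{Condition UE.} The $\omega_e$ are i.i.d., not a.s.\ constant, and lie in $[\kappa,\kappa^{-1}]$ for some $\kappa>0$.
\medskip

Let $c_x=\sum_{y\sim x}\omega_{x,y}$. Under the quenched law $\Po^x$, the walk $X$ starts at $x$ and jumps from $y$ to $z$ at rate $\omega_{y,z}/c_y$. We use continuous time to avoid parity issues. Let $\bar a$ be the homogenized conductance, $\bar c=\IE c_0$ and $D=\bar a/\bar c$, so that the limiting Brownian motion has generator $D\Delta$. Take an integer $W=W_n$ such that, for some $\eps_0\in(0,1/4)$,
\begin{equation}\label{range}
n^{\eps_0}\le W\le n^{1/2-\eps_0}.
\end{equation}
Take any starting point $x=(x_1,0)$ with $0<x_1<W$, possibly depending on $n$, and set
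\[
\Lambda_n=\{0<X_1(s)<W\text{ for all }s\le n\},\qquad Z^n(t)=(Dn)^{-1/2}X'(nt),\quad t\in[0,1].
\]
We denote by $\Qo$ the law of $Z^n$ under $\Po^x[\,\cdot\mid\Lambda_n]$, and by $\mathtt d$ the Prokhorov distance between laws on the Skorokhod space.

Next we recall the limiting objects. Let $B$ be the Brownian motion in $\R^m$ with generator $\Delta$, started at $0$, and let $P_B$ be its law. Let $\xi$ be a white noise on $\R^m$. Fix a smooth even probability density $\varrho$ supported in the unit ball, and put $\varrho_\delta=\delta^{-m}\varrho(\cdot/\delta)$. For $\sigma\ge0$ define the probability measure
\[
\Pi_\sigma^\delta(dB)=\frac1{\Zc_\sigma^\delta}\exp\Big\{-\sigma\int_0^1(\varrho_\delta*\xi)(B_t)\,dt\Big\}P_B(dB).
\]
For $m\le3$, as $\delta\to0$, the measure $\Pi^\delta_\sigma$ converges in probability to the \emph{white noise polymer} $\Pi_\sigma$. After multiplication by deterministic constants, $\Zc^\delta_\sigma$ converges to a positive variable $\Zc_\sigma$. This is the value at $(1,0)$ of the renormalized solution of the parabolic Anderson model $\partial_tv=\Delta v-\sigma\xi v$, $v(0,\cdot)=1$. See~\cite{HL2} for $\Zc_\sigma$ and~\cite{CC} for the polymer on a torus. We do not rely on these results: both convergences are obtained in Section~\ref{s_end}.

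The strength of the noise is given in terms of box energies. Let $\ell$ be a power of $2$ and let $\Box$ be a translate of $\{0,\dots,\ell\}^d$. Its edges are by definition the translates of $(y,y+\mathbf e_i)$, $y\in[0,\ell)^d$. Put
\[
\sE_\Box=\min\Big\{\sum_{e\in\Box}\omega_e(\nabla v(e))^2: v=x_1\text{ on }\partial\Box\Big\},\qquad \sM_\Box=2\sum_{e\in\Box}\omega_e .
\]
The covariance matrix of $\ell^{-d/2}(\sE_\Box,\sM_\Box)$ has a limit $(q_{ij})$, see Lemma~\ref{l_noise}. Define
\[
q=\tfrac38(q_{11}+D^2q_{22})-\tfrac14Dq_{12},\qquad
\sigma_n^2=\frac{4\pi^4q}{\bar a^2}\,\frac{(Dn)^{(5-d)/2}}{W^5}.
\]
By the Cauchy--Schwarz inequality, $q\ge D^2q_{22}/4=dD^2\operatorname{Var}\omega_e>0$. Our main result is the following.

\begin{theo}\label{main}
Assume Condition UE and~\eqref{range}.
\begin{itemize}
\item[(i)] If $W\ge n^{(5-d)/10+\eps_0}$, which is automatic for $d\ge5$, then $\IP$-a.s.\ $\Qo\to P_B$ weakly.
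\item[(ii)] If $d\in\{2,3,4\}$ and $\sigma_n\to\sigma\in[0,\infty)$, then the random measure $\Qo$ converges in distribution to $\Pi_\sigma$. We have $\Pi_0=P_B$, while $\Pi_\sigma\ne P_B$ a.s.\ for every $\sigma>0$.
\item[(iii)] In the setting of (ii), if $x_1=\lfloor W/2\rfloor$, there are deterministic $A_n$ such that $(\Qo,\,e^{A_n}\Po^x[\Lambda_n])$ converges in distribution to $(\Pi_\sigma,\Zc_\sigma)$.
\end{itemize}
\end{theo}

The critical widths are thus $n^{3/10}$, $n^{1/5}$ and $n^{1/10}$ for $d=2,3,4$. We do not treat the regime $\sigma_n\to\infty$, where localization is to be expected. Parts (ii) and (iii) will follow from a quantitative coupling.

\begin{theo}\label{coupling}
Let $d\in\{2,3,4\}$ and fix $\eps_0$ and $\sigma_*<\infty$. For every small enough $a>0$ there is $c>0$ with the following property. Let $n$ be a large real number, and let $W$ satisfy~\eqref{range} and $\sigma_n\le\sigma_*$. Then $\omega$ and $\xi$ can be coupled so that, for each $\delta'\in[W^{-2a},W^{-a}]$, with probability at least $1-W^{-c}$,
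\[
\mathtt d(\Qo,\Pi^{\delta'}_{\sigma_n})\le W^{-c}
\quad\text{and, if }x_1=\lfloor W/2\rfloor,\quad
\big|\log\Po^x[\Lambda_n]+A-\log\Zc^{\delta'}_{\sigma_n}\big|\le W^{-c},
\]
where $A=A(n,W,\delta')$ is deterministic.
\end{theo}

The exponent can be guessed as follows. Confinement costs about $W^{-2}$ per unit of time. Averaged over the region of volume $Wn^{m/2}$ available to the walk, this rate has relative fluctuations of order $(Wn^{m/2})^{-1/2}$. Their total effect is of order $nW^{-2}(Wn^{m/2})^{-1/2}\asymp\sigma_n$.

The closest earlier results are of two kinds. Energies in stochastic homogenization are known to fluctuate like a white noise~\cite{BSW,DGO}, and Duerinckx~\cite{Due} deduced Gaussian fluctuations of Dirichlet eigenvalues in a fixed domain; see also~\cite{BFK}. There the noise is a vanishing first-order correction, whereas here it acts at all orders and, for $d=3,4$, has to be renormalized. On the other side, the white noise Anderson Hamiltonian was constructed in~\cite{AC,Lab}, and it is the limit of planar lattice models with a potential whose strength is tuned to zero~\cite{CGP}. Our model has no potential and no small coupling constant. We know of no earlier derivation of this operator, or of its polymer, from a uniformly elliptic operator in divergence form.

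The proof uses neither regularity structures nor an expansion in the noise. We transform the killed walk by a stationary positive function $\psi$, and we transform a continuum model built from the same conductances by an analogous function $\bar u$. Both are normalized by their means, which takes care of all renormalization constants. The influence of an edge on $\psi$ or $\bar u$ is given by a Green function, and the two Green functions are close when $\psi$ and $\bar u$ are. The Efron--Stein inequality turns this into a contraction. Several ingredients are borrowed. The function $\psi$ is a variant of the landscape function of~\cite{FM}, and the transformation is related to the exponential transform of~\cite{HL1}. Estimating through influences is the method of~\cite{GO} in homogenization and of~\cite{LOTT} for singular SPDEs.

Section~\ref{s_aux} constructs $\psi$ and proves the auxiliary estimates. Section~\ref{s_comp} compares $\psi$ with $\bar u$. The two theorems are proved in Section~\ref{s_proof}.

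We write $c,C$ for positive constants that may change from line to line. An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $K$, it fails with probability at most $W^{-K}$ for large $W$. As in~\cite{EKY}, $F\prec G$ and $F=\Op(G)$ mean that, for every $\eps>0$, w.o.p.\ $|F|\le W^\eps G$. Such bounds hold simultaneously for all sites, edges and test functions that appear in them. A quantity is \emph{negligible} if it is $\prec W^{-K}$ for every $K$, and negligible terms are usually omitted.

\section{Auxiliary results}\label{s_aux}

Put $\alpha=\eps_0/(100d)$. The exponent $b\in(0,1)$ depends only on $d$ and is fixed in Section~\ref{s_paths}. The exponent $a\le\alpha/2$ is chosen last. For $\delta\in[W^{-2a},W^{-a/2}]$ set
\[
R=\delta^b\sqrt{Dn},\qquad \mu=D/R^2,\qquad \tau=n\mu=\delta^{-2b},\qquad \sN=\tfrac12\bar aWR^{m-2}.
\]
Then $R\ge W^{1+10\alpha}$. Let $\varsigma^2=R^{4-m}W^{-5}$ if $m\le3$ and $\varsigma^2=W^{-d}$ if $m\ge4$. Under the hypotheses of Theorem~\ref{main}(i), or those of Theorem~\ref{coupling}, $\varsigma$ is bounded by a negative power of $W$. The letter $\eta$ stands for any bound $W^{-c}\delta^{-C}$ with $c,C$ depending only on $d$ and $\alpha$. Finitely many of these occur, and we take $a$ so small that all of them are at most $\delta$.

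Let $\ell$ be the power of $2$ in $[W^{3/4},2W^{3/4})$, and let $T\in[n^2,2n^2]$ be a multiple of $\ell$. We periodize the environment in $x'$ with period $T$, keeping it unchanged in the period cell centered at $0$. This has a negligible effect, because $\Po^x[\Lambda_n]\ge e^{-n}$ while the walk leaves the cell before time $n$ with probability at most $e^{-cn^2}$. So we work on
\[
S=\{1,\dots,W-1\}\times(\Z/T\Z)^m,
\]
and functions on $S$ vanish on the walls $\{x_1=0\}$, $\{x_1=W\}$ unless stated otherwise. Put
\[
[x]=\min(x_1,W-x_1),\quad M=\{x\in S:[x]\ge W^{1-\alpha}\},\quad k=\pi/W,\quad \ph(x)=\sin kx_1,\quad\lambda_0=Dk^2,
\]
and $Hf(x)=c_x^{-1}\sum_{y}\omega_{x,y}(f(x)-f(y))$. Note that $\ph\asymp[x]/W$. For $e=(y,y+\mathbf e_i)$ we write $\nabla f(e)=f(y+\mathbf e_i)-f(y)$, and a function of sites evaluated at $e$ is evaluated at $y$.

\subsection{Known estimates}

We use the following results.

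\smallskip\noindent\textbf{(K1)} By~\cite{Del}, uniformly in $\omega$, the probability $\Po^x[X(t)=y]$ is bounded above and below by expressions $Ct^{-d/2}e^{-c|x-y|^2/t}$ for $t\ge1\vee|x-y|$. Hence mean exit times from balls of radius $r$ are at most $Cr^2$. Also, from any point with $[x]\le r$, a wall is hit before time $r^2$ with probability at least $c$. By~\cite[Lemma 2.2]{GGPV}, the walk doubles its distance to a wall before hitting that wall with probability at least $c$.

\smallskip\noindent\textbf{(K2)} On $\Z^d$ there are harmonic functions $p_i=x_i+\chi_i$ and fields $s_{ijl}=-s_{ilj}$ such that $\omega\nabla_jp_i-\bar a\one_{i=j}=\sum_l\nabla^*_ls_{ijl}$. All $L^p(\IP)$-norms of $(\chi,s)(x)-(\chi,s)(0)$ are $O(\log(2+|x|))$; see~\cite{DGO} and~\cite[Corollary 1]{GQ}. So $\chi,s\prec1$ on boxes of polynomial size. Summing by parts and using skew-symmetry, we get for any functions $A,z$ with $Az$ supported in such a box
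\begin{equation}\label{twoscale}
\sum_eA(e)\big(\omega_e\nabla p_i(e)-\bar a\nabla x_i(e)\big)\nabla z(e)\prec\sum|\nabla A|\,|\nabla z|,
\end{equation}
where the last sum is over pairs of edges at bounded distance. We use this only for Green functions $z$ that are negligible at distance $T/4$ from their pole. On the torus we therefore take the correctors of an i.i.d.\ environment that agrees with ours within that distance.

\smallskip\noindent\textbf{(K3)} By~\cite[Theorem 2(iii), $k=0$]{AD}, there are variables $\mathcal X_e$ with stretched exponential tails such that $|\nabla v(e)|\le\mathcal X_er^{-1}\sup|v|$ for every $v$ harmonic in the ball of radius $r$ about $e$. It follows that for arbitrary $v$ and $2\le r\le W$,
\begin{equation}\label{lip}
\nabla v(e)\prec r^{-1}\sup_{B(e,r)}|v|+r\sup_{B(e,r)}|Hv|.
\end{equation}
Indeed, by (K1) the harmonic extension $v_j$ of $v$ into $B(e,2^j)$ differs from $v$ by at most $C4^j\sup|Hv|$. Apply the harmonic estimate to each $v_j-v_{j+1}$ and to the last $v_j$, and sum.

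\smallskip\noindent\textbf{(K4)} Let $\omega^e$ be $\omega$ with $\omega_e$ resampled. Write $F^e=F(\omega^e)$ and $\Delta_eF=F^e-F$. By~\cite{BBLM}, $\|F-\IE F\|_p\le C_p\|(\sum_e(\Delta_eF)^2)^{1/2}\|_p$ for $p\ge2$. Hence, if $|F|\le W^C$ and $\sum_e(\Delta_eF)^2\prec G^2$ with $G\ge W^{-C}$ deterministic, then $F-\IE F\prec G$. Note that every w.o.p.\ statement about $\omega$ also holds for all the $\omega^e$.

\smallskip\noindent\textbf{(K5)} By~\cite{Dav}, a nearest-neighbor chain with total jump rates at most $2$ and reversible measure $\hat c$ goes from $x$ to $y$ in time $t$ with probability at most $C(\hat c_y/\hat c_x)^{1/2}e^{-c\min(r^2/t,r)}$, where $r=|x-y|$.

\smallskip\noindent\textbf{(K6)} Uniformly parabolic equations in divergence form on $\R^m$ with bounded potential satisfy Gaussian heat kernel bounds, Nash's H\"older estimate and the parabolic Harnack inequality. The constants depend only on $m$, the ellipticity and the bound on the potential~\cite{Ar}.

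\smallskip
We add one elementary fact. Let $\Ec(f,f)=\sum_ea_e(\nabla f)^2+\sum_xk_xf^2$ with $a,k\ge0$. Suppose that $0\le z\le W^C$ and that $\Ec(z,f)=\sum\beta f$ for all $f$, where $\beta$ is a probability vector. Choosing $f=\log(1+W^Kz)$ gives
\begin{equation}\label{entropy}
\sum_e a_e\frac{(\nabla z(e))^2}{z^+(e)+W^{-K}}\le C_K\log W,
\end{equation}
where $z^+(e)$ is the larger of the values of $z$ at the ends of $e$. Since $K$ is arbitrary, the term $W^{-K}$ creates only negligible errors.

\subsection{Two approximate ground states}

\begin{lm}\label{l_h}
For $1\le r\le W$ we have $H^{-1}\one_{\{[\cdot]\le r\}}(x)\prec r[x]$. The function $h=(\lambda_0H^{-1})^2\ph$ satisfies
\[
\ph\prec h\prec\ph,\qquad h-\ph\prec W^{-1/2},\qquad Hh-\lambda_0h\prec W^{-5/2}\ph .
\]
\end{lm}
\textit{Proof.} Let $[x]\le r\le W/3$. By optional stopping for the martingale $p_1(X)$, the walk from $x$ reaches $\{[\cdot]\ge r\}$ before a wall with probability $([x]+\Op(1))/(r+\Op(1))$. This is $\prec[x]/r$. Conversely, $[x]/r$ is $\prec$ this probability, since by (K1) the walk first reaches distance $W^\eps$ from the wall with probability at least $W^{-C\eps}$. By (K1) again, the mean time spent in $\{[\cdot]\le r\}$ is at most $Cr^2$ from any point. Splitting $\{[\cdot]\le r\}$ into dyadic layers gives the first claim, and in particular $H^{-1}1\prec W^2\ph$. The lower bound with $r=W/4$ gives $W^2\ph\prec H^{-1}\ph$. So both $h_1=\lambda_0H^{-1}\ph$ and $h$ are comparable to $\ph$ in the sense of $\prec$.

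We claim that $h_1-\ph\prec W^{-1/2}$. Let $z$ solve $cHz=\one_{\{x\}}$, so that $h_1(x)=\lambda_0\sum c\ph z$. We have $\sum z\le CW^2$, and~\eqref{entropy} gives $\sum|\nabla z|\prec W$. The function $\tilde\ph=\ph+\chi_1\ph'$ is $\Op(W^{-1})$ on the walls, and $\nabla\tilde\ph=\ph'\nabla p_1+\Op(W^{-2})$. By~\eqref{twoscale} and summation by parts,
\[
\ph(x)=\sum_e\omega_e\nabla\tilde\ph\nabla z+\Op(W^{-1})=\lambda_0\sum\bar c\,\ph z+\Op(W^{-1}).
\]
By Hoeffding's inequality, the partial sums of $(c-\bar c)\ph$ along lines in direction $\mathbf e_1$ are $\prec W^{1/2}$. Another summation by parts gives $\lambda_0\sum(c-\bar c)\ph z\prec W^{-1/2}$, and the claim follows. Finally, $h-h_1=\lambda_0H^{-1}(h_1-\ph)\prec W^{-1/2}\ph$ and $Hh=\lambda_0h_1$.
\qed

The function $h$ is a ground state only to precision $W^{-5/2}$, while we need precision $1/n$. The natural candidate is $\mu(H-\lambda+\mu)^{-1}\ph$, for a suitable $\lambda$. To control it a priori we add a penalty, which will turn out to be inactive. Let $\pen(u)=(u-\frac32)_+-(\frac12-u)_+$. For $|\lambda-\lambda_0|\le W^{-2-8\alpha}$ consider
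\begin{equation}\label{psi}
(H-\lambda+\mu)\psi+2\lambda_0\one_M\,\ph\,\pen(u)=\mu\ph,\qquad u=\psi/\ph .
\end{equation}

\begin{lm}\label{l_psi}
For every $\omega$, equation~\eqref{psi} has a unique positive solution, and $\psi\le W^C$. Moreover,
\begin{equation}\label{psibounds}
\ph\prec\psi\prec\ph,\qquad H\psi-\lambda\psi\prec W^{-2-4\alpha}\ph,\qquad\nabla\psi\prec W^{-1}.
\end{equation}
One can choose a deterministic $\lambda$ such that $\IE u(x)-1\prec W^{-\alpha}$ for $x\in M$.
\end{lm}
\textit{Proof.} By the Poincar\'e inequality in the two thin layers forming $S\setminus M$, the operator $A=H-\lambda+\mu+2\lambda_0\one_M$ satisfies $A\ge H/2\ge cW^{-2}$ on $\ell^2(c)$. Its inverse preserves positivity. Equation~\eqref{psi} reads
\[
\psi=A^{-1}\big(\mu\ph+2\lambda_0\one_M\ph\,(u-\pen(u))\big),\qquad u-\pen(u)\in[\tfrac12,\tfrac32].
\]
Brouwer's theorem gives a solution, and $\psi\le W^C$. After division of~\eqref{psi} by $\psi$, the zeroth order terms are strictly increasing in $\psi(x)$, because $\pen(u)/u$ is nondecreasing. Looking at a maximum of their ratio, we see that a positive subsolution lies below a positive supersolution. This gives uniqueness, and hence continuity in $\lambda$.

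Let $v=H^{-1}(\ph\one_{S\setminus M})$ and $h^\pm=h\pm W^{-2-4\alpha}v$. By Lemma~\ref{l_h}, $v\prec W^{2-2\alpha}\ph$. Therefore $h^\pm/\ph=1+\Op(W^{-6\alpha})$ on $M$, and
\[
(H-\lambda+\mu)h^\pm=\pm W^{-2-4\alpha}\ph\one_{S\setminus M}+\Op(W^{-2-6\alpha}\ph).
\]
So w.o.p.\ $(\frac32+W^{-4\alpha})h^+$ is a supersolution and $(\frac12-W^{-4\alpha})h^-$ is a subsolution: on $M$ the penalty dominates, and off $M$ the first term on the right does. Thus $\ph\prec\psi\prec\ph$ and $\pen(u)\prec W^{-4\alpha}$ on $M$, which gives the second bound in~\eqref{psibounds}. The third follows from~\eqref{lip} with $r=[e]/2$, and is immediate when $[e]\le4$.

At the upper end of the range of $\lambda$, w.o.p.\ $\frac54h$ is a subsolution. At the lower end, w.o.p.\ $\frac34h$ is a supersolution. So we can choose $\lambda$ with $\IE u=1$ on $\{x_1=\lfloor W/2\rfloor\}$. Finally,
\[
\sum_{e=xy\subset S}\omega_eh(x)h(y)\big(\nabla(\psi/h)\big)^2=\sum c\,\psi\Big(H\psi-\psi\frac{Hh}h\Big)\prec W^{-2-4\alpha}|S|.
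\]
On $M$ we have $W^{-\alpha}\prec h$. By Cauchy--Schwarz along lines in direction $\mathbf e_1$, the average over $x'$ of $|u(x_1,x')-u(\lfloor W/2\rfloor,x')|$ is $\prec W^{-\alpha}$ whenever $[x]\ge W^{1-\alpha}$. Stationarity in $x'$ completes the proof.
\qed

From now on $\lambda$ is fixed in this way.

\subsection{The transformed walk}

Let $\hat X$ be the walk on $S$ with jump rates $\omega_{x,y}\psi(y)/(c_x\psi(x))$. It is reversible for $\hat c_x=c_x\psi(x)^2$, and w.o.p.\ its total rates are at most $2$. Let $\hat p_t$ be its transition density with respect to $\hat c$. For $\nu\ge1$ let $G_\nu$ be the Green function of the form
\[
\Ec_\nu(f,f)=\Ec(f,f)+\mu\sum\hat c\,\Big(\nu-1+\frac\ph\psi\Big)f^2,\qquad \Ec(f,f)=\sum_{e=xy\subset S}\omega_e\psi(x)\psi(y)(\nabla f)^2 .
\]
Sums involving gradients of functions attached to $\hat X$ run over edges inside $S$. Let $\T=(\R/(T/R)\Z)^m$. Given a site $x_0$, put $y_0=x_0'/R$ and
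\[
\Gamma(y)=(|y-y_0|+W/R)^{-(m-2)_+}(1+|y-y_0|)^{-10d},\qquad y\in\T .
\]
Set also $t_0=W^{2+\alpha}$.

\begin{lm}\label{l_green}
(i) For $t_0/2\le t\le T^2$ we have $\hat p_t\prec W^{-1}t^{-m/2}$. W.o.p., for $t\le T^2$, the walk $\hat X$ moves by $r$ before time $t$ with probability at most $W^Ce^{-c\min(r^2/t,r)}$.

(ii) Let $z=\sum_x\beta(x)G_\nu(x,\cdot)$, where $\beta$ is a probability vector supported within distance $W$ of $x_0$. Then $z\le z_1+z_2$, where $z_2(x)\prec\sN^{-1}\Gamma(x'/R)$, and $z_1$ is negligible at distance more than $2W^{1+\alpha}$ from $x_0$ and satisfies $\sum\hat cz_1\le t_0$ and $z_1\le t_0\max(\beta/\hat c)$. Moreover,
\begin{equation}\label{zsums}
\mu\sum\ph^2z\prec1,\qquad\sum_e\ph^2\frac{(\nabla z)^2}{z^+}\prec1,\qquad\sum_e\ph^2|\nabla z|\prec R .
\end{equation}
\end{lm}
\textit{Proof.} The interval $\{1,\dots,W-1\}$ with weights $\ph(j)^2$ and conductances $\ph(j)\ph(j+1)$ has spectral gap $2(\cos k-\cos2k)\asymp W^{-2}$. Tensorize this with the Poincar\'e inequality in cubes of side about $r\in[W,T]$, and use~\eqref{psibounds}. For $K=W^\eps$ we get w.o.p.
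\[
\|f\|^2_{\ell^2(\hat c)}\le Kr^2\Ec(f,f)+K(Wr^m)^{-1}\|f\|^2_{\ell^1(\hat c)} .
\]
Applied to $\hat p_t(x,\cdot)$, this yields $\hat p_{2t}(x,x)\le K(Wr^m)^{-1}+W^Ce^{-2t/(Kr^2)}$. Take $r=\sqrt t/K$ to obtain the first claim. The second follows from (K5) and the strong Markov property at the exit time.

For (ii), note that $G_\nu\le\int_0^\infty e^{-\mu't}\hat p_t\,dt$ with $\mu'=\mu\min(\ph/\psi)$, and $\mu\prec\mu'$. Let $z_1$ and $z_2$ be the contributions of $t\le t_0$ and $t>t_0$. The claims on $z_1$ follow from (i) and the symmetry of $\hat p_t$. At distance $r$ from $x_0$, only times $W^{-\eps}(r+W)^2\le t\le W^\eps R^2$ contribute to $z_2$. Integrating $W^{-1}t^{-m/2}$ over them gives the bound. The first estimate in~\eqref{zsums} comes from $\Ec_\nu(z,1)=1$, the second is~\eqref{entropy}, and the third follows from these two.
\qed

We now estimate influences. Fix $x_0\in M$, let $\beta_0$ be the uniform law on $B(x_0,W^{1-2\alpha})$, and put $\Theta=\ph(x_0)^{-1}\sum\beta_0\psi$. By~\eqref{psibounds},
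\begin{equation}\label{theta}
\Theta-u(x_0)\prec W^{-\alpha}.
\end{equation}

\begin{lm}\label{l_small}
We have $\Delta_e\Theta\prec W^{-2}\Gamma^*(e)$, where
\[
\Gamma^*(x)=\sN^{-1}\Gamma(x'/R)+W^{2-d+(2d+3)\alpha}\one\{|x'-x_0'|\le3W^{1+\alpha}\}.
\]
Consequently $\max_M|u-1|\prec\varsigma+W^{-\alpha}$, and w.o.p.\ the penalty in~\eqref{psi} vanishes.
\end{lm}
\textit{Proof.} Let $s(x)\in[0,1]$ be the slope of $\pen$ between $u(x)$ and $u^e(x)$, with $s=\pen'(u+)$ if they are equal. Let $g$ solve $c(H-\lambda+\mu+2\lambda_0\one_Ms)g=\beta_0/\ph(x_0)$. Subtract the equations for $\psi$ and $\psi^e$, each multiplied by its own weights $c$, and test with $g$. This gives
\begin{equation}\label{infl}
\Delta_e\Theta=-\Delta_e\omega_e\Big(\nabla g(e)\nabla\psi^e(e)-\sum_{y\in e}g(y)\,H^e\psi^e(y)\Big).
\end{equation}
Since $\pen(u)/u$ is nondecreasing, $su\ge\pen(u)$. Hence $(H-\lambda+\mu+2\lambda_0\one_Ms)\psi\ge\mu\ph$. Conjugating by $\psi$, we see that $g$ is well defined and
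\begin{equation}\label{gz}
0\le g\le\Theta\,\psi\,z,
\end{equation}
where $z$ is as in Lemma~\ref{l_green} with $\nu=1$ and $\beta=\beta_0\psi/\sum\beta_0\psi$. There is equality if the penalty vanishes for both $\omega$ and $\omega^e$.

Lemma~\ref{l_green} now gives $g\prec\ph\Gamma^*$, and the equation for $g$ gives $Hg\prec W^{-2}\Gamma^*$. By~\eqref{lip} with $r=[e]/2$ we get $\nabla g\prec\Gamma^*/W$. Together with~\eqref{psibounds} and~\eqref{infl}, this proves the first claim.

We have $\int\Gamma^2\prec1$ for $m\le4$ and $\int\Gamma^2\le C(R/W)^{m-4}$ for $m\ge5$. Therefore
\[
\sum_eW^{-4}\Gamma^*(e)^2\prec R^{4-m}W^{-5}\int\Gamma^2+W^{-d+(5d+5)\alpha}\prec\varsigma^2+W^{-1}.
\]
The second claim follows from (K4), \eqref{theta} and Lemma~\ref{l_psi}.
\qed

\section{Comparison with a continuum model}\label{s_comp}

In this section we assume the hypotheses of Theorem~\ref{coupling}, so $m\le3$. The exception is Lemma~\ref{l_hom}, which also covers the setting of Theorem~\ref{main}(i).

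\subsection{The noise}

Consider the boxes $\Box$ of the grid $\ell\Z^d$ that lie in $\{0\le x_1\le W\}$. Let $x_\Box$ be the lowest corner of $\Box$ and let $v_\Box$ be the minimizer for $\sE_\Box$. Define the independent variables
\[
Y_\Box=\cos^2(kx_{\Box,1})(\sE_\Box-\IE\sE_\Box)-D\sin^2(kx_{\Box,1})(\sM_\Box-\IE\sM_\Box).
\]
Let $U$ be the function
\[
\frac{k^2}{\sN}\sum_\Box Y_\Box\,\varrho_\delta(\,\cdot-x'_\Box/R)
\]
on $\T$, truncated at $\pm\delta^{-m}$.

\begin{lm}\label{l_noise}
(i) For $e\in\Box$ we have $\Delta_e\sE_\Box=\Delta_e\omega_e\nabla v_\Box(e)\nabla v^e_\Box(e)$ and $\nabla v_\Box\prec1$. If $e$ is at distance at least $W^{5/8}$ from $\partial\Box$, then $\nabla h(e)=\ph'(e)\nabla v_\Box(e)+\Op(W^{-9/8})$.

(ii) The covariance matrix of $\ell^{-d/2}(\sE_\Box,\sM_\Box)$ is $(q_{ij})+O(\ell^{-1/4})$.

(iii) W.o.p.\ the truncation is inactive, $U\prec\delta^{-m/2}$, and each derivative of $U$ is $\prec\delta^{-C}$. There is a white noise $\tilde\xi$ on $\T$ such that
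\[
U-\tilde\sigma\,\varrho_\delta*\tilde\xi\prec\eta,\qquad\tilde\sigma^2=4\pi^4q\,\bar a^{-2}R^{4-m}W^{-5}.
\]
In lattice units, this noise does not depend on $\delta$.
\end{lm}
\textit{Proof.} The identity in (i) follows by testing the equations for $v_\Box$ and $v^e_\Box$ with their difference. The maximum principle for $v_\Box-p_1$ gives $v_\Box-x_1\prec1$, hence $\nabla v_\Box\prec1$. On $\Box$, the function $h-\ph(x_\Box)-\ph'(x_\Box)(v_\Box-x_{\Box,1})$ is $\prec W^{-1/2}$ and its image under $H$ is $\prec W^{-2}$. Apply~\eqref{lip} with $r=W^{5/8}$.

For (ii), divide a box $\Box$ of side $2\ell$ into $2^d$ boxes $\Box'$. The function $v_\Box-v_{\Box'}$ is harmonic in $\Box'$ and is $\prec1$, so its gradient at $e$ is $\prec(1+\operatorname{dist}(e,\partial\Box'))^{-1}$. By (i) and (K4), $\sE_\Box-\sum\sE_{\Box'}$ has variance $\prec\ell^{d-1}$, while $\sE_\Box$ has variance $\prec\ell^d$. As $\sM$ is additive, the normalized covariances at $\ell$ and $2\ell$ differ by $\Op(\ell^{-1/2})$. Sum over dyadic scales.

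For (iii), let $S_j$ be the sum of the $Y_\Box$ in the $j$th column of boxes. The $S_j$ are i.i.d. The functions $\cos^4$, $\sin^4$ and $\cos^2\sin^2$ have means $\frac38,\frac38,\frac18$, so (ii) gives $\operatorname{Var}S_j=s^2(1+O(W^{-c}))$ with $s^2=qW\ell^m$. By (K4), $Y_\Box\prec\ell^{d/2}$ and $S_j\prec s$. The $L^1$-Wasserstein distance between a standardized sum of independent variables and the normal law is at most a constant times the Lyapunov ratio~\cite{Ess}. So we can couple the $S_j$, independently in $j$, with centered Gaussians $S_j'$ of variance $s^2$ in such a way that $\IE|S_j-S_j'|\le sW^{-c}$. Then also $\IE|S_j-S'_j|^2\prec s^2W^{-c}$.

Choose $\tilde\xi$ so that its integral over the base of the $j$th column, scaled by $1/R$, is $S_j'(qWR^m)^{-1/2}$. Note that $\tilde\sigma^2=k^4\sN^{-2}qWR^m$. Replacing $S_j$ by $S_j'$ in $U$ costs $\Op(\eta)$, by Bernstein's inequality. Replacing the resulting Riemann sum by $\tilde\sigma\varrho_\delta*\tilde\xi$ also costs $\Op(\eta)$. The bounds on $U$ and its derivatives follow from (K4).
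\qed

For $|\bar\lambda|\le2\delta^{-m}$ consider on $\T$ the equation
\begin{equation}\label{ubar}
(-\Delta+U-\bar\lambda+1)\bar u+20\delta^{-m}\pen(\bar u)=1 .
\end{equation}
The constants $\frac14$ and $2$ are a sub- and a supersolution. As in Lemma~\ref{l_psi}, there is a unique positive solution, and $\frac14\le\bar u\le2$. At the upper end of the range of $\bar\lambda$ the constant $\frac54$ is a subsolution, and at the lower end $\frac34$ is a supersolution. So we can fix a deterministic $\bar\lambda$ with $\IE\bar u(0)=1$. The function $\IE\bar u$ has period $\ell/R$, and $|\nabla\bar u|\le C\delta^{-m}$. Hence $\IE\bar u=1+O(\eta)$ everywhere.

Let $\bar G_\nu$ be the Green function of $-\dv(\bar u^2\nabla\,\cdot)+\bar u+(\nu-1)\bar u^2$, and write $\bar G=\bar G_1(y_0,\cdot)$. By (K6) and since $m\le3$,
\begin{equation}\label{GL2}
\int\bar G^2\le C,\qquad\int_{|y-y_0|\le r}\bar G^2\le Cr .
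\end{equation}
The argument leading to~\eqref{gz} shows that
\begin{equation}\label{inflbar}
|\Delta_e\bar u(y_0)|\le\bar u(y_0)\int\bar G\,\bar u\,\bar u^e|\Delta_eU|\prec\frac{k^2}\sN(\varrho_\delta*\bar G)(x'_\Box/R),\qquad e\in\Box .
\end{equation}
If the penalty vanishes for both $\omega$ and $\omega^e$, then exactly $\Delta_e\bar u(y_0)=-\bar u(y_0)\int\bar G\bar u\bar u^e\Delta_eU$.

We have $k^4\sN^{-2}WR^m\asymp\varsigma^2$. So \eqref{GL2}, \eqref{inflbar} and (K4), applied on a fine net of points, give
\begin{equation}\label{ubarsmall}
\sup|\bar u-1|\prec\varsigma+\eta,\qquad\sup|\Delta_e\bar u|\prec\eta .
\end{equation}
In particular the penalty vanishes w.o.p. Then each derivative of $\bar u$ is $\prec\delta^{-C}$. Evaluating~\eqref{ubar} at the extrema of $\bar u$ gives $\bar\lambda\prec\delta^{-m/2}$, so $\Delta\bar u\prec\delta^{-m/2}$. The interior gradient estimate on balls of radius $\delta^{m/4}$ yields $\nabla\bar u\prec\delta^{-m/4}$. Thus
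\begin{equation}\label{osc}
\bar u(y)-\bar u(\tilde y)\prec\delta^{1/4}\qquad\text{for }|y-\tilde y|\le2\delta .
\end{equation}

In the setting of Theorem~\ref{main}(i) we take instead $U=0$, $\bar\lambda=0$ and $\bar u=1$, in any dimension. In both settings we put
\[
\rho=\max_{x\in M}|u(x)-\bar u(x'/R)|.
\]
A function on $\T$ is regarded as a function on $S$ through $x\mapsto x'/R$.

\subsection{Comparison of Green functions}

For $z$ as in Lemma~\ref{l_green} define its profile
\[
\hat z(y)=\bar aR^{m-2}\sum_{j=1}^{W-1}\ph(j)^2z(j,\lfloor Ry\rfloor),\qquad y\in\T .
\]
Since $\sum_j\ph(j)^2=W/2$, this is $\sN$ times a weighted average of $z$ across the slab. Let $\|f\|=\min(\|f\|_\infty,\|f\|_{L^2})$ if $m\le3$, and $\|f\|=\|f\|_\infty$ otherwise. What matters in the next lemma is that the errors are linear in $\rho_0$, with no negative power of $\delta$ in front of it.

\begin{lm}\label{l_hom}
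Suppose that $\rho\prec\rho_0$ with $\rho_0\le1$ deterministic, and let $1\le\nu\le\delta^{-1}$. Then, for $f\in C^2(\T)$ and $j=1,2$,
\begin{align}
\mu\sum c\,\ph^{2-j}\psi^jzf-\int\hat z\,\bar u^jf&\prec\rho_0\|f\|_\infty+\eta\|f\|_{C^1},\label{avg}\\
\int\big(\hat z-\bar G_\nu(y_0,\cdot)\big)f&\prec\nu\rho_0\|f\|+\eta\|f\|_{C^2}.\label{hom}
\end{align}
\end{lm}
\textit{Proof.} By Lemma~\ref{l_green},
\begin{equation}\label{layer}
\mu\sum_{[x]\le3W^{1-\alpha}}\ph^2z\prec W^{-3\alpha}+\mu t_0\le\eta .
\end{equation}
So in~\eqref{avg} we may replace $\psi$ by $\ph\bar u$, at cost $(\rho_0+\eta)\|f\|_\infty$. Next replace $z$ by $\hat z/\sN$. Since $\ph$ increases towards the middle of the slab, the relative cost is at most $C\mu W\sum\ph^2|\nabla z|\prec W/R$. Finally, $\sum_{x_1}(c-\bar c)\ph^2\prec W^{1/2}$ on every line, so $c$ may be replaced by $\bar c$. As $\mu\bar c=\bar aR^{-2}$, what remains is a Riemann sum for the integral in~\eqref{avg}.

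To prove~\eqref{hom}, let $w=\bar G_\nu f$. Then $\|w\|_\infty\le C\|f\|$ by (K6) and~\eqref{GL2}, and $\|w\|_{C^3}\prec\delta^{-C}\|f\|_{C^2}$ by Schauder estimates. Index the coordinates of $\T$ by $i=2,\dots,d$, and put $\tilde w=w+R^{-1}\sum_{i\ge2}\chi_i\partial_iw$ on $S$. By the definition of $z$,
\[
\Ec_\nu(\tilde w,z)=\sum\beta\tilde w=w(y_0)+\Op(\eta\|f\|_{C^2}).
\]
By~\eqref{avg}, the zeroth order part of $\Ec_\nu(\tilde w,z)$ equals $\int\hat z(\bar u+(\nu-1)\bar u^2)w$, up to the error allowed in~\eqref{hom}.

For the gradient part we use
\[
\nabla\tilde w=R^{-1}\sum_i\partial_iw\,\nabla p_i+\Op(R^{-2}\|w\|_{C^2}),\qquad\nabla p_i\prec1 .
\]
Let $\zeta(x_1)$ be a cutoff that vanishes for $[x]\le W^{1-\alpha}+1$, equals $1$ for $[x]\ge2W^{1-\alpha}$, and has gradient $O(W^{\alpha-1})$. On its support,
\[
\psi(x)\psi(y)=\ph^2\bar u^2\big(1+\Op(\rho_0+\delta^{-C}W^{\alpha-1})\big)\qquad\text{for }e=xy .
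\]
Apply~\eqref{twoscale} with $A=\zeta\ph^2\bar u^2R^{-1}\partial_iw$, and then remove $\zeta$. We obtain
\[
\Ec(\tilde w,z)=\frac{\bar a}R\sum_{i\ge2}\sum_{e\parallel\mathbf e_i}\ph^2\bar u^2\partial_iw\,\nabla z(e)+\Op\Big(\frac1R\sum_e\ph^2E\,|\nabla z|\Big),
\]
where
\[
E=\rho_0|\nabla w|+\delta^{-C}\|f\|_{C^2}\big(W^{\alpha-1}+\one\{[e]\le3W^{1-\alpha}\}\big).
\]
After summation by parts on the torus, the main term is $-\int\hat z\dv(\bar u^2\nabla w)+\Op(\eta\|f\|_{C^2})$. Added to the zeroth order part, it gives $\int\hat zf$.

It remains to bound the error. By Cauchy--Schwarz and~\eqref{zsums}, its square is $\prec R^{-2}\sum\ph^2E^2z^+$. By Lemma~\ref{l_green} and~\eqref{layer}, this is
\[
\prec\rho_0^2\int\Gamma|\nabla w|^2+\eta\|f\|_{C^2}^2 .
\]
On any ball of radius $r\le1$, Caccioppoli's inequality gives
\[
\int_{B_r}|\nabla w|^2\le Cr^{m-2}\|w\|_\infty^2+C\|w\|_\infty\int_{B_{2r}}|f|\le Cr^{m-2}\|f\|^2 .
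\]
Sum over the $O(\log W)$ dyadic scales in $[W/R,1]$ about $y_0$, and over unit balls elsewhere. For $m=1$ only unit balls are needed. This gives $\int\Gamma|\nabla w|^2\prec\|f\|^2$.
\qed

\subsection{The contraction}

\begin{prop}\label{p_contr}
Under the hypotheses of Theorem~\ref{coupling}, $\rho\prec\delta^{1/4}$.
\end{prop}
\textit{Proof.} We show that, for deterministic $\rho_0\in[\delta^{1/4},1]$,
\begin{equation}\label{step}
\rho\prec\rho_0\quad\Longrightarrow\quad\rho\prec\varsigma\rho_0+\delta^{1/4}.
\end{equation}
Since $\rho\prec1$ and $\varsigma\le C\sigma_*\delta^{b/2}$, finitely many iterations then prove the proposition.

Fix $x_0\in M$ and let $F=\Theta-\bar u(y_0)$. By~\eqref{theta} and the choice of $\lambda$ and $\bar\lambda$, we have $\IE F\prec\eta$. By (K4) and~\eqref{theta}, it suffices to prove
\begin{equation}\label{goal}
\sum_e(\Delta_eF)^2\prec\varsigma^2\rho_0^2+\delta .
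\end{equation}
Call an edge $e$ \emph{good} if $[e]\ge3W^{1-\alpha}$, if $y:=e'/R$ satisfies $|y-y_0|\ge4\delta$, and if $e$ is at distance at least $W^{5/8}$ from the boundary of its box. By Lemma~\ref{l_small}, \eqref{GL2} and~\eqref{inflbar}, the other edges contribute $\Op(\delta)$ to~\eqref{goal}. Here we use $\int_{|y-y_0|\le4\delta}\Gamma^2\le C\delta$, which holds because $m\le3$.

Let $e\in\Box$ be good. On $B(e,[e]/2)\subset M$, the function $v=\psi-\bar u(y)h$ satisfies $v\prec\rho_0[e]/W$ and $Hv\prec\rho_0W^{-2}$, by Lemmas~\ref{l_h} and~\ref{l_psi}. So~\eqref{lip} and Lemma~\ref{l_noise}(i) give
\[
\nabla\psi(e)=\bar u(y)\ph'(e)\nabla v_\Box(e)+\Op(\rho_0/W).
\]
The variable $\rho^e$ has the law of $\rho$, and $\Delta_e\bar u\prec\eta$. So the same formula holds for $\psi^e$, with $v_\Box^e$ in place of $v_\Box$. Also, $H^e\psi^e=\lambda_0\ph\bar u(y)+\Op(\rho_0W^{-2})$ at the ends of $e$.

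W.o.p.\ there is equality in~\eqref{gz}, with $z$ not depending on $e$. Insert $g=\Theta\psi z$ into~\eqref{infl}. By Lemma~\ref{l_noise}(i),
\[
\Delta_e\omega_e\big(\ph'(e)^2\nabla v_\Box\nabla v_\Box^e-2\lambda_0\ph(e)^2\big)=k^2\Delta_eY_\Box+\Op(\eta W^{-2}).
\]
Using also $\Theta=\bar u(y_0)+\Op(\rho_0)$, we get
\begin{equation}\label{fine1}
\Delta_e\Theta=-k^2\Delta_eY_\Box\,\bar u(y_0)\bar u(y)^2z(e)+\Op\big(\rho_0W^{-2}z(e)+W^{-1}\ph|\nabla z(e)|\big).
\end{equation}
On the other hand, the exact formula after~\eqref{inflbar}, together with~\eqref{ubarsmall} and~\eqref{osc}, gives
\begin{equation}\label{fine2}
\Delta_e\bar u(y_0)=-\frac{k^2}{\sN}\Delta_eY_\Box\,\bar u(y_0)\bar u(y)^2(\varrho_\delta*\bar G)(x_\Box'/R)\,\big(1+\Op(\delta^{1/4})\big).
\end{equation}

Where $|x'/R-y_0|\ge\delta$, Lemma~\ref{l_green} gives $z\prec(\sN\delta)^{-1}$. By~\eqref{zsums},
\begin{equation}\label{energy}
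\sum_{e:\,|e'/R-y_0|\ge2\delta}\ph^2(\nabla z)^2\prec(\sN\delta)^{-1}.
\end{equation}
Since $W^{-2}\sN^{-1}\asymp\varsigma^2W^2/R^2$, the squares of the error terms in~\eqref{fine1} and~\eqref{fine2} sum to $\Op(\varsigma^2\rho_0^2+\eta)$. We may also replace $x'_\Box/R$ by $y$ in~\eqref{fine2}, at cost $\Op(\eta)$. Therefore
\[
\sum_{e\text{ good}}(\Delta_eF)^2\prec\varsigma^2(\rho_0^2+I)+\eta,\qquad I=\frac1{WR^m}\sum_{e\text{ good}}\big(\sN z(e)-(\varrho_\delta*\bar G)(e'/R)\big)^2 .
\]
To bound $I$, write
\[
\sN z-\varrho_\delta*\bar G=(\sN z-\hat z)+(\hat z-\varrho_\delta*\hat z)+\varrho_\delta*(\hat z-\bar G).
\]
For the first term, use the weighted Poincar\'e inequality across the slab, the bound $\ph\ge W^{-\alpha}$ on $M$, and~\eqref{energy}. Its contribution is $\prec W^{2+2\alpha}R^{-2}\delta^{-1}\le\eta$. By Jensen's inequality and~\eqref{energy}, the rescaled discrete Dirichlet integral of $\hat z$ over $\{|y-y_0|\ge2\delta\}$ is $\prec\delta^{-1}$. So the second term contributes $\Op(\delta^2\cdot\delta^{-1})$. For the third, apply~\eqref{hom} with $\nu=1$ to $f=\varrho_\delta*f_0$, where $\|f_0\|_{L^2}\le1$. By duality, $\|\varrho_\delta*(\hat z-\bar G)\|_{L^2}\prec\rho_0$. Thus $I\prec\rho_0^2$, and~\eqref{goal} follows.
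\qed

\section{Proof of the theorems}\label{s_proof}

\subsection{Coupling of the paths}\label{s_paths}

Let $\Pi_U$ be the law of $(\tau^{-1/2}B_{\tau t})_{t\le1}$ under the probability measure with density $\Zc_U^{-1}\exp\{-\int_0^\tau U(B_s)ds\}$. From now on $c$ may depend on $a$.

\begin{prop}\label{p_paths}
In either setting, suppose that $\rho\prec\delta^{1/4}$. Then w.o.p.
\[
\mathtt d(\Qo,\Pi_U)\le W^{-c},\qquad\Po^x[\Lambda_n]=\frac4\pi e^{-\lambda n+\bar\lambda\tau}\psi(x)\,\Zc_U\,(1+O(W^{-c})).
\]
\end{prop}
\textit{Proof.} We work on the event that both penalties vanish. Put $V=1-\ph/\psi$ and $\bar V=1-1/\bar u$, so that $V\prec1$ and $|\bar V|\le1$. By~\eqref{psi}, for any path functional $\Phi$,
\[
\mathtt E^x_\omega[\Phi;\Lambda_n]=e^{-\lambda n}\psi(x)\,\hat{\mathtt E}^x\Big[\Phi\,e^{\mu\int_0^nV(\hat X_s)ds}\,\psi(\hat X_n)^{-1}\Big].
\]
Let $\bar X$ be the diffusion with generator $\bar u^{-2}\dv(\bar u^2\nabla\,\cdot)$. In the same way, by~\eqref{ubar}, weighting $B$ by $e^{\bar\lambda\tau-\int_0^\tau U}$ amounts to weighting $\bar X$ by $e^{\int_0^\tau\bar V}\bar u(0)/\bar u(\bar X_\tau)$. The last ratio is $1+O(W^{-c})$ and can be dropped.

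\smallskip\noindent\emph{Step 1: the factor $1/\psi$.} Let $p=\hat p_{t_0}(x_*,\cdot)$ for an arbitrary $x_*\in S$, and let $\bar p$ be its $\ph^2$-weighted average across the slab. By the spectral theorem and Lemma~\ref{l_green}(i),
\[
\Ec(p,p)\le t_0^{-1}\hat p_{t_0}(x_*,x_*)\prec W^{-1}t_0^{-m/2-1}.
\]
Moreover, $p$ is negligible outside a set of $\Op(Wt_0^{m/2})$ sites. The Cauchy--Schwarz and weighted Poincar\'e inequalities give $\sum\ph|p-\bar p|\prec Wt_0^{-1/2}=W^{-\alpha/2}$. On every line across the slab, Lemma~\ref{l_small} and Hoeffding's inequality give
\[
\frac{\sum_{x_1}c\psi}{\sum_{x_1}c\psi^2}=\frac{2W/\pi}{W/2}\,(1+O(W^{-c})).
\]
Since $\sum c\psi^2p=1$, it follows that $\hat{\mathtt E}^{x_*}[\psi(\hat X_{t_0})^{-1}]=\sum c\psi p=\frac4\pi+O(W^{-c})$, uniformly in $x_*$. Also, $\mu t_0V\prec\eta$. So $1/\psi(\hat X_n)$ can be replaced by $4/\pi$, with a relative error $O(W^{-c})$ in the density of the path up to time $n-t_0$.

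\smallskip\noindent\emph{Step 2: passage to Poisson times.} We now measure time in units of $1/\mu$ and distances along the slab in units of $R$, so that both processes run for time $\tau$. Let $\nu=\tau^8$ and $J=\lfloor\nu\tau\rfloor$. Let $T_1<T_2<\cdots$ be an independent Poisson process of rate $\nu$. As $T_J-\tau$ is of order $\tau^{-7/2}$, replacing $\int_0^\tau$ by $\int_0^{T_J}$ in the weights changes the weighted laws in total variation, and their masses in relative terms, by $O(W^{-c})$.

Under the new weights, the positions at the times $T_j$ form inhomogeneous Markov chains. Their transition kernels are
\[
\frac{K(x,x_+)Z_{j}(x_+)}{Z_{j+1}(x)}\quad\text{and}\quad\frac{\bar K(y,y_+)\bar Z_{j}(y_+)}{\bar Z_{j+1}(y)},\qquad j=J-1,\dots,0,
\]
where
\[
K(x,x_+)=\nu\mu G_\nu(x,x_+)\hat c_{x_+},\quad\bar K(y,y_+)=\nu\bar G_\nu(y,y_+)\bar u(y_+)^2,\quad Z_j=K^j1,\quad\bar Z_j=\bar K^j1 .
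\]
We need three facts.

First, both kernels have mass $1+o(1)$. By Lemma~\ref{l_green}(i) and (K6), they give mass at most $e^{-\tau^2}$ to steps longer than $1$. Since $|\log Z_j|,|\log\bar Z_j|\prec\tau$, such steps can be ignored.

Second,
\begin{equation}\label{harnack}
\bar Z_j(y)\le C\bar Z_j(\tilde y)\qquad\text{for }|y-\tilde y|\le3 .
\end{equation}
Indeed, $\bar Z_j$ is a mixture over $t$ of the functions $\bar Z(t,y)=\bar{\mathtt E}^ye^{\int_0^t\bar V}$. These lie in $[e^{-1},e]$ for $t\le1$. For $t\ge1$, the Harnack inequality gives $\bar Z(t,y)\le C\bar Z(t+1,\tilde y)\le Ce\bar Z(t,\tilde y)$.

Third, by (K6) and~\eqref{osc} there is $\theta\in(0,\frac14]$, depending only on $d$, with the following property: shifting either variable of $\bar K$ by at most $\delta$ changes $\bar K(y,\cdot)$ by $\Op(\nu\delta^\theta)$ in $L^1$. We fix $b=\theta/300$, so that $\nu\le\delta^{-1}$. Let $\varrho_\delta*K(x,\cdot)$ denote the projection of $K(x,\cdot)$ to $\T$, convolved with $\varrho_\delta$. For $\|f_0\|_\infty\le1$, apply~\eqref{avg} to $\varrho_\delta*f_0$ and~\eqref{hom} to $\bar u^2(\varrho_\delta*f_0)$. By duality, w.o.p.
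\begin{equation}\label{tv}
\|\varrho_\delta*K(x,\cdot)-\bar K(y,\cdot)\|_{L^1}\le\eps_1:=\nu^2\delta^{\theta/2}\qquad\text{whenever }|y-x'/R|\le\delta .
\end{equation}

By~\eqref{harnack} and the continuity of $\bar K$ in its first variable, $\bar Z_j$ varies by a factor $1+O(\eps_1)$ over distance $\delta$. By~\eqref{harnack} and~\eqref{tv}, we then have $K\bar Z_j=(1+O(\eps_1))\bar Z_{j+1}$. Since $K$ is positive, induction gives
\begin{equation}\label{ratio}
Z_j=(1+O(j\eps_1))\bar Z_j,\qquad j\le J .
\end{equation}
Suppose that the two chains are at $x$ and $y$, with $|y-x'/R|\le\delta$. Add an independent variable with density $\varrho_\delta$ to the next rescaled position $x_+'/R$ of the first chain. By \eqref{harnack}--\eqref{ratio}, the law of the result is within $O(J\eps_1)$ in total variation of the law of $y_+$. So the chains can be coupled to stay within distance $\delta$ at all $J$ steps, except on an event of probability
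\[
O(J^2\eps_1)=O(\tau^{34}\delta^{\theta/2})=O(\delta^{\theta/4}).
\]
The case $j=J$ of~\eqref{ratio} proves the formula for $\Po^x[\Lambda_n]$.

\smallskip\noindent\emph{Step 3: intermediate times.} Before weighting, the following holds outside an event of probability $W^Ce^{-c\tau^2}$: we have $|T_j-j/\nu|\le\tau^{-2}$ for all $j\le J$, and neither process moves by more than $1$ in a subinterval of $[0,\tau+1]$ of length $4\tau^{-2}$. All the weights used above, once normalized, have second moment at most $e^{\tau W^\eps}$. So the exceptional event remains negligible after weighting. This also covers the final interval, of length $\mu t_0\le\tau^{-2}$, left out in Step 1.

Hence, with probability $1-O(W^{-c})$, the coupled paths stay within bounded distance during $[0,\tau]$. On the scale of $Z^n$ this distance is $O(\tau^{-1/2})=O(\delta^b)$.
\qed

\noindent\textit{Proof of Theorem~\ref{coupling}.} Given $\delta'$, define $\delta$ by $\delta^{1+b}=\delta'$. Propositions~\ref{p_contr} and~\ref{p_paths} apply, and $\psi(x)=1+O(W^{-c})$ w.o.p.\ when $x_1=\lfloor W/2\rfloor$. By Lemma~\ref{l_noise}(iii), replacing $U$ by $\tilde\sigma\varrho_\delta*\tilde\xi$ changes the weight by a factor $1+\Op(\tau\eta)$.

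Extend $\tilde\xi$ from the period cell to a white noise on $\R^m$. Both the periodic and the extended potential are $\prec\delta^{-C}(1+|y|)$, and the cell has side at least $n$. So the paths that leave the cell carry negligible weight in both models.

Finally, rescale space by $\tau^{1/2}$ and time by $\tau$. The strength of the noise becomes $\tilde\sigma\tau^{1-m/4}=\sigma_n$, and the mollification scale becomes $\delta\tau^{-1/2}=\delta'$. The resulting white noise $\xi$ does not depend on $\delta$.
\qed

\subsection{Proof of Theorem~\ref{main}}\label{s_end}

\emph{Part (i).} Take $U=0$ and $\delta=W^{-a}$. By Lemma~\ref{l_small}, $\rho\prec\varsigma+W^{-\alpha}$. Here $\varsigma\le Cn^{-5\eps_0/2}$ if $d\le4$, and $\varsigma=W^{-d/2}$ otherwise. So $\rho\prec\delta^{1/4}$ for small $a$. Proposition~\ref{p_paths} gives $\mathtt d(\Qo,P_B)\le W^{-c}$ w.o.p. Since $W\ge n^{\eps_0}$, the Borel--Cantelli lemma applies along the integers $n$.

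\smallskip\noindent\emph{Existence of the limits.} Let $m\le3$. We claim that, uniformly in $\sigma\le\sigma_*$, for small $\delta$ and all $\delta'\in[\delta/2,\delta]$, there is a deterministic $A$ such that with probability at least $1-\delta^c$
\begin{equation}\label{cauchy}
\mathtt d(\Pi^\delta_\sigma,\Pi_\sigma^{\delta'})+\big|\log\Zc_\sigma^\delta-\log\Zc_\sigma^{\delta'}-A\big|\le\delta^c .
\end{equation}
If $\sigma\le\delta^m$, then with such probability both potentials are bounded by $\delta^{m/4}(1+|y|)$, and~\eqref{cauchy} holds with $A=0$. Otherwise, take a small $a$ that is admissible in Theorem~\ref{coupling} for $\eps_0=1/11$, and put $W=\lceil\delta^{-2/(3a)}\rceil$. Then $\delta,\delta'\in[W^{-2a},W^{-a}]$. Choose the real number $n$ so that $\sigma_n=\sigma$. Then $W^3\le n\le CW^{10}$, so~\eqref{range} holds. Theorem~\ref{coupling} compares both continuum models with the same walk, using the same $\xi$, and this proves~\eqref{cauchy}.

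Summing~\eqref{cauchy} over dyadic scales, we find that $\Pi^\delta_\sigma$, and $\log\Zc^\delta_\sigma$ minus suitable constants, converge in probability as $\delta\to0$, uniformly in $\sigma\le\sigma_*$. The limits are $\Pi_\sigma$ and $\log\Zc_\sigma$.

\smallskip\noindent\emph{Parts (ii) and (iii).} Fix a small $\delta$. By Theorem~\ref{coupling} and~\eqref{cauchy}, for large $n$ the pair $(\Qo,\log\Po^x[\Lambda_n])$ is within $C\delta^c$ of $(\Pi^\delta_{\sigma_n},\log\Zc^\delta_{\sigma_n})$, with probability at least $1-C\delta^c$. The second coordinates are compared up to a deterministic shift, and only when $x_1=\lfloor W/2\rfloor$. For fixed $\delta$, the continuum pair is a.s.\ continuous in $\sigma$. Letting $n\to\infty$ and then $\delta\to0$ proves the convergence in (ii). Letting $\delta=\delta_n\to0$ slowly enough defines the constants $A_n$ and proves (iii).

Clearly $\Pi_0=P_B$. Let $\sigma>0$ and let $f\not\equiv0$ be a smooth function with compact support. By the Cameron--Martin theorem, the law of $\xi+tf$ is equivalent to that of $\xi$ for each real $t$. Passing to the limit in the definition of $\Pi^\delta_\sigma$, we get a.s.
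\[
\Pi_\sigma[\xi+tf](dB)\ \propto\ e^{-\sigma t\int_0^1f(B_s)ds}\,\Pi_\sigma[\xi](dB).
\]
The integral is not constant under $P_B$. So the events $\{\Pi_\sigma[\xi+tf]=P_B\}$, $t\in\R$, are pairwise disjoint up to null sets. If one of them had positive probability, all of them would, which is impossible for an uncountable family. Hence $\Pi_\sigma\ne P_B$ almost surely.
\qed

\begin{thebibliography}{99}\small

\bibitem{AC} \textsc{R.~Allez, K.~Chouk} (2015) The continuous Anderson hamiltonian in dimension two. arXiv:1511.02718.

\bibitem{AD} \textsc{S.~Armstrong, P.~Dario} (2018) Elliptic regularity and quantitative homogenization on percolation clusters. \textit{Comm.\ Pure Appl.\ Math.} \textbf{71}, 1717--1849.

\bibitem{Ar} \textsc{D.G.~Aronson} (1968) Non-negative solutions of linear parabolic equations. \textit{Ann.\ Scuola Norm.\ Sup.\ Pisa} \textbf{22}, 607--694.

\bibitem{Bis} \textsc{M.~Biskup} (2011) Recent progress on the random conductance model. \textit{Probab.\ Surveys} \textbf{8}, 294--373.

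\bibitem{BFK} \textsc{M.~Biskup, R.~Fukushima, W.~K\"onig} (2016) Eigenvalue fluctuations for lattice Anderson Hamiltonians. \textit{SIAM J.\ Math.\ Anal.} \textbf{48}, 2674--2700.

\bibitem{BSW} \textsc{M.~Biskup, M.~Salvi, T.~Wolff} (2014) A central limit theorem for the effective conductance: linear boundary data and small ellipticity contrasts. \textit{Comm.\ Math.\ Phys.} \textbf{328}, 701--731.

\bibitem{BBLM} \textsc{S.~Boucheron, O.~Bousquet, G.~Lugosi, P.~Massart} (2005) Moment inequalities for functions of independent random variables. \textit{Ann.\ Probab.} \textbf{33}, 514--560.

\bibitem{CC} \textsc{G.~Cannizzaro, K.~Chouk} (2018) Multidimensional SDEs with singular drift and universal construction of the polymer measure with white noise potential. \textit{Ann.\ Probab.} \textbf{46}, 1710--1763.

\bibitem{CCK} \textsc{Z.-Q.~Chen, D.A.~Croydon, T.~Kumagai} (2015) Quenched invariance principles for random walks and elliptic diffusions in random media with boundary. \textit{Ann.\ Probab.} \textbf{43}, 1594--1642.

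\bibitem{CGP} \textsc{K.~Chouk, J.~Gairing, N.~Perkowski} (2017) An invariance principle for the two-dimensional parabolic Anderson model with small potential. \textit{Stoch.\ PDE Anal.\ Comput.} \textbf{5}, 520--558.

\bibitem{Dav} \textsc{E.B.~Davies} (1993) Large deviations for heat kernels on graphs. \textit{J.\ London Math.\ Soc.} \textbf{47}, 65--72.

\bibitem{Del} \textsc{T.~Delmotte} (1999) Parabolic Harnack inequality and estimates of Markov chains on graphs. \textit{Rev.\ Mat.\ Iberoamericana} \textbf{15}, 181--232.

\bibitem{Due} \textsc{M.~Duerinckx} (2021) Eigenvalue fluctuations for random elliptic operators in homogenization regime. arXiv:2104.09416.

\bibitem{DGO} \textsc{M.~Duerinckx, A.~Gloria, F.~Otto} (2020) The structure of fluctuations in stochastic homogenization. \textit{Comm.\ Math.\ Phys.} \textbf{377}, 259--306.

\bibitem{EKY} \textsc{L.~Erd\H os, A.~Knowles, H.-T.~Yau} (2013) Averaging fluctuations in resolvents of random band matrices. \textit{Ann.\ Henri Poincar\'e} \textbf{14}, 1837--1926.

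\bibitem{Ess} \textsc{C.-G.~Esseen} (1958) On mean central limit theorems. \textit{Kungl.\ Tekn.\ H\"ogsk.\ Handl.\ Stockholm} \textbf{121}.

\bibitem{FM} \textsc{M.~Filoche, S.~Mayboroda} (2012) Universal mechanism for Anderson and weak localization. \textit{Proc.\ Natl.\ Acad.\ Sci.\ USA} \textbf{109}, 14761--14766.

\bibitem{GGPV} \textsc{C.~Gallesco, N.~Gantert, S.~Popov, M.~Vachkovskaia} (2011) A conditional quenched CLT for random walks among random conductances on $\Z^d$. arXiv:1108.5616.

\bibitem{GO} \textsc{A.~Gloria, F.~Otto} (2011) An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \textit{Ann.\ Probab.} \textbf{39}, 779--856.

\bibitem{GQ} \textsc{A.~Gloria, S.~Qi} (2026) Moment bounds on correctors for the degenerate random conductance model. arXiv:2605.20115.

\bibitem{HL1} \textsc{M.~Hairer, C.~Labb\'e} (2015) A simple construction of the continuum parabolic Anderson model on $\R^2$. \textit{Electron.\ Commun.\ Probab.} \textbf{20}, paper No.~43.

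\bibitem{HL2} \textsc{M.~Hairer, C.~Labb\'e} (2018) Multiplicative stochastic heat equations on the whole space. \textit{J.\ Eur.\ Math.\ Soc.} \textbf{20}, 1005--1054.

\bibitem{Lab} \textsc{C.~Labb\'e} (2019) The continuous Anderson hamiltonian in $d\le3$. \textit{J.\ Funct.\ Anal.} \textbf{277}, 3187--3235.

\bibitem{LOTT} \textsc{P.~Linares, F.~Otto, M.~Tempelmayr, P.~Tsatsoulis} (2024) A diagram-free approach to the stochastic estimates in regularity structures. \textit{Invent.\ Math.} \textbf{237}, 1469--1565.

\end{thebibliography}
\end{document}
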